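\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\dd}{{\rm d}}
\newcommand{\db}{\bar\partial}
\begin{document}

\title{\bf Chiral Fourier analysis and positive discrete spectrum\\
on the quotients of anti-de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the positive $L^2$-eigenvalues of the Laplacian, together with their eigenspaces, on the quotient of the anti-de Sitter quadric of dimension $d+1\geq 3$ by an arbitrary properly discontinuous group $\Gamma\subset O(2,d)$. The chiral Fourier-Helgason transformation of Bros and Moschella is applied to $\Gamma$-periodic functions and shown to satisfy a Plancherel formula. The positive eigenvalues are of the form $k(k-d)$, with $k>d$ an integer, and the transformation identifies each eigenspace with the space of square-integrable holomorphic automorphic forms of weight $k$ on a pair of Lie balls.

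Every positive eigenvalue turns out to have {\it infinite} multiplicity. All the values $k(k-d)$ allowed by parity do occur, except possibly when $d=2$ and $\Gamma$ is a finite extension of a lattice in $SL_2(\R)$. This settles Kannaka's question on the finiteness of the stable multiplicities: on every closed anti-de Sitter 3-manifold the eigenvalue $4m(m-1)$ has infinite multiplicity for all $m\geq 44$, and the bound $44$ is optimal.
\end{abstract}

\section{Introduction}

The Laplacian $\square$ of a Lorentzian manifold is not elliptic. Even on a closed manifold, no general principle provides it with non-constant eigenfunctions or decides whether its eigenspaces have finite dimension. For locally symmetric spaces these problems have been taken up by F. Kassel and T. Kobayashi \cite{KK1,KK2}. Their basic examples are the quotients $\Gamma\backslash X$ of the anti-de Sitter quadric $X$, of dimension $d+1$, by properly discontinuous subgroups $\Gamma$ of $O(2,d)$.

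On $X$ itself the positive $L^2$-eigenvalues are the numbers $\lambda_k=k(k-d)$, with $k>d$ an integer. It is shown in \cite{KK1}, by means of Poincar\'e series, that these eigenvalues survive in the quotient (up to parity) beyond a threshold depending on $\Gamma$, provided $\Gamma$ satisfies a quantitative form of properness called sharpness. Cocompact groups are sharp \cite{KT}, but there are proper actions whose orbits grow arbitrarily fast \cite{Kan2}. The existence of eigenvalues on a general quotient is the first of the open questions listed in Chapter 1 of \cite{KK2}.

As for multiplicities, K. Kannaka \cite{Kan1} proved that for $d=2$ and $\Gamma$ finitely generated, the multiplicity of $\lambda_{2m}=4m(m-1)$ tends to infinity with $m$. For closed manifolds he proved the same for the {\it stable multiplicity}, which is the best lower bound valid for all small deformations of the structure. He left open whether this stable multiplicity is finite; the subject is taken up again in section 6 of \cite{KanK}. Infinite multiplicities are known for {\it standard} quotients, where $\Gamma$ lies in a subgroup $U(1,d/2)$. In dimension three this is due to Kassel and Kobayashi (see Remark 1.2 of \cite{Kan1}), and for compact standard quotients of all dimensions to S. Mehdi and M. Olbrich \cite{MO}. These results rest on the representation theory of $U(1,d/2)$, which is of no help when $\Gamma$ is, for instance, Zariski dense in $O(2,d)$.

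\vskip 0.2cm
In this article we give {\sl a complete description of the positive discrete spectrum of $\Gamma\backslash X$, assuming only that the action is properly discontinuous.} We prove that:

i) the positive eigenvalues are among the $\lambda_k$, and the eigenspace of $\lambda_k$ is isomorphic, by an explicit transformation, to the space $\A_k(\Gamma)$ of square-integrable holomorphic automorphic forms of weight $k$ (Theorem \ref{T1});

ii) every $\lambda_k$ with $k>d$ ($k$ even if $-1\in\Gamma$) has infinite multiplicity, apart from one family of groups, for $d=2$, where the multiplicity is zero or infinite according to an explicit criterion (Theorem \ref{T2});

iii) on every closed anti-de Sitter 3-manifold the stable multiplicity of $4m(m-1)$ is infinite for $m\geq44$, and this bound cannot be lowered (Theorem \ref{T3}).

\noindent
The non-positive part of the spectrum, which \cite{MO} also studies in the standard case, is not treated here.

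\vskip 0.2cm
The guiding idea comes from the work of J. Bros and U. Moschella \cite{BM} on the one-sheeted hyperboloid, which is the case $d=1$, $\Gamma=\{1\}$. They analyse the discrete series by the plane waves $[x\cdot\xi]^{-k}$, where $\xi$ lies in one of two ``chiral'' domains of the {\sl complex} light-cone. The transform of a function is then holomorphic in $\xi$, and it is inverted by recognizing a reproducing kernel in the composition of two plane waves. (For a related construction on more general symmetric spaces see \cite{GKO}.) Now the plane waves are integrable on $X$ exactly when $\lambda_k>0$. The transformation therefore applies to bounded $\Gamma$-periodic functions and turns them into automorphic forms. The composition of two periodized plane waves will produce the Bergman kernel of $\A_k(\Gamma)$, in the role played by the Cauchy kernel in \cite{BM}. In this way a hyperbolic equation on $\Gamma\backslash X$ is exchanged for the Cauchy-Riemann equations on a space which has infinite volume even when $\Gamma\backslash X$ is compact. This is the origin of the infinite multiplicities.

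The periodized plane waves are the Poincar\'e series of \cite{KK1}. Their convergence in $L^1$ is immediate, and the difficulty is to place them in $L^2$ without counting orbits. For this we combine a ground state transformation with the wave equation method \cite{Ch,CGT} and a doubling identity familiar from the theory of evenly positive definite functions \cite{Be}. The same argument expresses the Bergman kernel as a Poincar\'e series, a classical formula which has been established under various other hypotheses in \cite{LZ,ILMM,Sun}. To produce automorphic forms we transplant them from limits of conjugates of $\Gamma$, in the spirit of the limit multiplicity method \cite{DW}. The limits are supplied by theorems of M. Fr\k{a}czyk and T. Gelander \cite{FG} and of Kassel \cite{Kas}.

\vskip 0.2cm
Section 2 describes the geometry. Section 3 proves the square-integrability of the Poincar\'e series, and section 4 the Plancherel formula. The multiplicities are computed in section 5, and the consequences for closed manifolds are drawn in section 6.

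\section{The anti-de Sitter quadric and the chiral domains of the complex cone}

\subsection{The quadric $X$ and its quotients}

Let $d\geq2$. The space $\R^{d+2}$ of the variables $x=(t_1,t_2,y)$, $y\in\R^d$, carries the form
\[ [x\cdot x']=t_1t_1'+t_2t_2'-y\cdot y' , \]
which we extend bilinearly to $\C^{d+2}$. We put $G=O(2,d)$ and $X=\{x\in\R^{d+2};\ [x\cdot x]=1\}$. We use the coordinates $(\theta,y)$ on $X$ given by
\[ x=(\cosh r\cos\theta,\ \cosh r\sin\theta,\ y),\qquad |y|=\sinh r , \]
and regard $y$ as a point of the hyperbolic space $\HH^d$ at distance $r$ from the origin. The metric $-[\dd x\cdot\dd x]$ has curvature $-1$, volume element $\dd\sigma=\dd\theta\,\dd y$ and Laplacian
\begin{equation}
\square=\Delta_{\HH^d}+\tanh r\,\partial_r-(\cosh r)^{-2}\,\partial_\theta^2 .
\label{box}
\end{equation}

Throughout, $\Gamma$ is a subgroup of $G$ acting properly discontinuously on $X$. It is then discrete. It may have torsion and need not be finitely generated. An {\it eigenfunction} is an element $u$ of $L^2(\Gamma\backslash X)$ which satisfies $\square u=\lambda u$ as a distribution on $X$. We call an integer $k$ {\it admissible} if $k>d$, with $k$ even in case $-1\in\Gamma$.

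\subsection{The domains $C_\rightarrow$, $C_\leftarrow$ and the automorphic forms}

Consider the $G$-invariant cone
\[ C^{(c)}=\{\xi\in\C^{d+2};\ [\xi\cdot\xi]=0,\ [\xi\cdot\bar\xi]>0\} \]
and its subset $C_1$ where $[\xi\cdot\bar\xi]=2$. The real and imaginary parts of a point of $C_1$ form an orthonormal pair, so $G$ acts transitively on $C_1$ with compact stabilizers. We take $\xi_0=(1,i,0)$ as base point.

Write $\xi=a\xi_0+a'\bar\xi_0+\zeta$ with $\zeta\in\C^d$. The conditions defining $C^{(c)}$ become $\zeta\cdot\zeta=4aa'$ and $|\zeta|^2<2|a|^2+2|a'|^2$, which force $|a|\neq|a'|$. Thus $C^{(c)}$ is the union of two complex conjugate domains, $C_\rightarrow$ where $|a|>|a'|$ and $C_\leftarrow$ where $|a|<|a'|$. The points of $C_\rightarrow$ are
\begin{equation}
\xi=a\,(\xi_0+(z\cdot z)\bar\xi_0+2z),\qquad a=\tfrac12[\xi\cdot\bar\xi_0]\in\C^*,\quad z\in{\mathcal B},
\label{param}
\end{equation}
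where ${\mathcal B}$ is the Lie ball
\[ {\mathcal B}=\{z\in\C^d;\ |z\cdot z|<1,\ N(z)>0\},\qquad N(z)=1+|z\cdot z|^2-2|z|^2 . \]
One has $[\xi\cdot\bar\xi]=2|a|^2N(z)$.

The manifold $D=C^{(c)}/\C^*$ consists of two copies of ${\mathcal B}$, and $G$ acts on it properly and holomorphically. The subgroup $K=SO(2)\times O(d)$ acts on ${\mathcal B}$ by the maps $z\mapsto e^{i\alpha}Rz$, $R\in O(d)$. We recall that $\omega=-i\partial\db\log N$ is a complete invariant K\"ahler metric. Its volume element $\dd v$ is a constant times $N^{-d}$ times Lebesgue measure, so its Ricci form is $-d\,\omega$.

The functions $F$ on $C^{(c)}$ with $F(c\xi)=c^{-k}F(\xi)$ for $c\in\C^*$ are the sections of a $G$-equivariant Hermitian line bundle ${\mathcal L}^k$ on $D$, the pointwise norm being $|F(\xi)|$ for $\xi\in C_1$. On $C_\rightarrow$ one has $F=a^{-k}h(z)$, with squared norm $|h|^2N^k$. Hence ${\mathcal L}^k$ has curvature $k\omega$.

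Let $Y$ be $X$ or $D$. For a function or section $f$ on $Y$ we put $gf=f\circ g^{-1}$ and
\[ \Theta f=\Theta_\Gamma f=\sum_{\gamma\in\Gamma}\gamma f . \]
The measure on $\Gamma\backslash Y$ is normalized by $\int_{\Gamma\backslash Y}\Theta f=\int_Yf$ for scalar $f$. The scalar product $\langle\cdot,\cdot\rangle$ is taken on $\Gamma\backslash Y$, so that $\langle\Theta f,u\rangle=\int_Yf\bar u$ for invariant $u$.

\begin{definition}
$\A_k(\Gamma)$ is the Hilbert space of $\Gamma$-invariant holomorphic sections of ${\mathcal L}^k$ which are square-integrable on $\Gamma\backslash D$.
\end{definition}

To each $\eta\in C_1$ we attach a plane wave $\psi_\eta$ on $X$ and a holomorphic section $b_\eta$ of ${\mathcal L}^k$:
\[
\psi_\eta(x)=[x\cdot\bar\eta]^{-k},\qquad
b_\eta(\xi)=\begin{cases}(\frac12[\xi\cdot\bar\eta])^{-k}&\text{if $\xi,\eta$ lie in the same domain,}\\ 0&\text{otherwise.}\end{cases}
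\]
They satisfy $g\psi_\eta=\psi_{g\eta}$ and $gb_\eta=b_{g\eta}$. They are well defined, since
\[ \psi_{\xi_0}=e^{ik\theta}(\cosh r)^{-k},\qquad b_{\xi_0}=a^{-k}\ \text{ on }C_\rightarrow . \]
Eq.~(\ref{box}) gives $\square\psi_\eta=\lambda_k\psi_\eta$, with $\lambda_k=k(k-d)$, for every integer $k$.

\begin{proposition}\label{conv}
For $k>d$ the series $E_\eta=\Theta\psi_\eta$ and $B_\eta=\Theta b_\eta$ converge absolutely, in $L^1(\Gamma\backslash X)$ and in $L^1_{loc}(D)$ respectively. In particular $\square E_\eta=\lambda_kE_\eta$, and the second series converges locally uniformly to a holomorphic section.
\end{proposition}
\begin{proof}
The number $I=\int_X|[x\cdot\xi]|^{-k}\dd\sigma$ does not depend on $\xi\in C_1$ and equals $2\pi\int(1+|y|^2)^{-k/2}\dd y<\infty$. This settles the case of $E_\eta$.

For $B_\eta$ we may conjugate $\Gamma$ and assume $\eta=\xi_0$. On $C_\rightarrow$ the Euclidean norm satisfies $|\xi|^2=2|a|^2+2|a'|^2+|\zeta|^2\leq8|a|^2$. So if $U\neq\emptyset$ is a bounded open subset of $X$, there is $c$ such that $|b_{\xi_0}(\xi)|\leq c\,|[x\cdot\xi]|^{-k}$ for all $x\in U$ and $\xi\in C^{(c)}$. By properness, there is an integer $n_U$ such that each point of $X$ lies in $\gamma U$ for at most $n_U$ elements $\gamma$. For $\xi\in C_1$ we get
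\[ \sigma(U)\sum_\gamma|b_{\xi_0}(\gamma^{-1}\xi)|\leq c\sum_\gamma\int_{\gamma U}|[x\cdot\xi]|^{-k}\dd\sigma\leq c\,n_UI . \]
Thus $\Theta|b_{\xi_0}|$ is bounded.
\end{proof}

\section{Square-integrability of the Poincar\'e series}

\subsection{Reduction to a diffusion operator}

We treat three cases at once. Each consists of a space $Y$, a $G$-invariant symmetric differential operator $A$, and a solution $\psi$ of $A\psi=0$. In the last two, $k>d$.
\begin{center}
\begin{tabular}{llll}
(I)& $Y=X$,& $A=-\square$,& $\psi=1$;\\
(II)& $Y=X$,& $A=\lambda_k-\square$,& $\psi=\psi_{\xi_0}$;\\
(III)& $Y=D$,& $A=2\db^*\db$ on ${\mathcal L}^k$,& $\psi=b_{\xi_0}$.
\end{tabular}
\end{center}
In cases (I) and (II) we put $Z=\HH^d$ and call {\it multiplier} any function on $Z$, viewed as a function on $X$ independent of $\theta$. In case (III) we put $Z={\mathcal B}=C_\rightarrow/\C^*$ and call multiplier any $K$-invariant function on $Z$.

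Let $\mu$ be the measure induced on $Z$ by $|\psi|^2\dd\sigma$, resp. $|\psi|^2\dd v$. It is finite in cases (II) and (III), with respective total masses
\[ \alpha_k=2\pi\int_{\R^d}(1+|y|^2)^{-k}\dd y,\qquad \beta_k=\int_{\mathcal B}N^k\,\dd v . \]
Let $L\geq0$ be the weighted Laplacian of $Z$ associated with the quadratic form $\int_Z|\dd\varphi|^2\dd\mu$.

\begin{proposition}\label{ground}
For every smooth multiplier $\varphi$ one has $A(\psi\varphi)=\psi\,L\varphi$.
\end{proposition}
\begin{proof}
In case (II), Eq.~(\ref{box}) gives
\[ \square(\psi\varphi)=\psi\,\big(\lambda_k\varphi+\Delta_{\HH^d}\varphi+(1-2k)\tanh r\,\partial_r\varphi\big), \]
and $\mu$ has density $2\pi(\cosh r)^{1-2k}$ with respect to the hyperbolic volume. This is the assertion. Case (I) is the same computation with $k=0$.

Consider case (III). Every $K$-orbit in ${\mathcal B}$ contains a point with orthogonal real and imaginary parts, and a reflection takes such a point to its conjugate. So the map $z\mapsto\bar z$ preserves each orbit, while it changes $\omega$ into $-\omega$. The Poisson bracket of two real multipliers $\varphi,\varphi'$ is therefore both even and odd under this map, and it vanishes. Consequently the pointwise products satisfy $2(\db\varphi,\db\varphi')=(\dd\varphi,\dd\varphi')$. As $\psi$ is holomorphic, we obtain for $\varphi'$ of compact support
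\[ \int_Z\psi^{-1}A(\psi\varphi)\,\varphi'\,\dd\mu=2\int_Z(\db\varphi,\db\varphi')\,\dd\mu=\int_Z(L\varphi)\,\varphi'\,\dd\mu . \]
Since $\psi$ transforms by a character of $K$, both $\psi^{-1}A(\psi\varphi)$ and $L\varphi$ are $K$-invariant. Hence they coincide.
\end{proof}

The manifold $Z$ is connected and complete, so the following standard facts apply \cite{Ch,Gr}. The operator $L$ is essentially self-adjoint on $C_c^\infty(Z)$ in $L^2(\mu)$. For $\varphi\in C_c^\infty(Z)$, the function $\cos(s\sqrt L)\varphi$ is smooth on $\R\times Z$ and supported within distance $|s|$ of ${\rm supp}\,\varphi$. The operators $e^{-tL}$ are contractions of $L^1(\mu)$ and of $L^\infty(\mu)$. If $\mu$ is finite, $e^{-tL}\varphi$ tends in $L^2(\mu)$ to the mean value of $\varphi$ as $t\to\infty$. Note that the functions of $L$ preserve the class of multipliers.

\subsection{Periodization of the heat flow}

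\begin{proposition}\label{heat}
Let $\varphi$ be a smooth multiplier of compact support. For $t\geq0$, $\psi\,e^{-tL}\varphi$ is integrable on $Y$, and $H_t=\Theta(\psi\,e^{-tL}\varphi)$ belongs to $L^2(\Gamma\backslash Y)$. One has
\begin{equation}
\langle H_t,H_{t'}\rangle=\langle H_{t+t'},H_0\rangle .
\label{double}
\end{equation}
If $u\in L^2(\Gamma\backslash Y)$ satisfies $Au=\nu u$ in the sense of distributions, with $\nu\in\R$, then
\begin{equation}
\langle H_t,u\rangle=e^{-\nu t}\langle H_0,u\rangle .
\label{pair}
\end{equation}
\end{proposition}
\begin{proof}
Put $f_s=\psi\cos(s\sqrt L)\varphi$. It is even in $s$, and $\partial_s^2f_s=-Af_s$ by Proposition \ref{ground}. Its norm in $L^2(Y)$ is at most $\|\varphi\|_{L^2(\mu)}$, and the volume of its support grows at most exponentially. Hence $\|f_s\|_{L^1(Y)}\leq ce^{c|s|}$ for some $c$.

The sums $W_s=\Theta f_s$ are locally finite. They are smooth, have compact support modulo $\Gamma$, and satisfy $\partial_s^2W_s=-AW_s$. Since $A$ is symmetric, the function $\Phi(s,s')=\langle W_s,W_{s'}\rangle$ satisfies $\partial_s^2\Phi=\partial_{s'}^2\Phi$. It is even in $s'$, so d'Alembert's formula gives
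\begin{equation}
\Phi(s,s')=\tfrac12\big(\kappa(s+s')+\kappa(s-s')\big),\qquad \kappa(s)=\langle W_s,W_0\rangle .
\label{dalembert}
\end{equation}
Now $|\kappa(s)|\leq\|f_s\|_{L^1(Y)}\sup|W_0|$. Taking $s=s'$ in (\ref{dalembert}), we see that {\sl the $L^2$-norm of $W_s$ grows at most exponentially, whatever the growth of the orbits of $\Gamma$.}

For $t>0$ let $p_t(s)=(4\pi t)^{-1/2}e^{-s^2/4t}$. By the spectral theorem $\psi e^{-tL}\varphi=\int p_t(s)f_s\,\dd s$, and this integral also converges in $L^1(Y)$. The map $\Theta$ is continuous from $L^1(Y)$ to $L^1(\Gamma\backslash Y)$, so $H_t=\int p_t(s)W_s\,\dd s$. By the previous bound this last integral converges in $L^2(\Gamma\backslash Y)$. Eq.~(\ref{double}) follows from (\ref{dalembert}) and $p_t*p_{t'}=p_{t+t'}$.

Finally, $\langle W_s,u\rangle=\int_Yf_s\bar u$ is an even function of $s$ annihilated by $\partial_s^2+\nu$. It is thus equal to $\cos(s\sqrt\nu)\langle W_0,u\rangle$, and integration against $p_t$ yields (\ref{pair}).
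\end{proof}

In each of the cases (II) and (III) we now fix a real smooth multiplier $\varphi$ of compact support, with $\int\varphi\,\dd\mu=\mu(Z)$.

\begin{proposition}\label{L2}
Let $k>d$, $g\in G$ and $\eta=g\xi_0$. Then $E_\eta\in L^2(\Gamma\backslash X)$ and $B_\eta\in\A_k(\Gamma)$. For every eigenfunction $u$ of eigenvalue $\lambda_k$ and every $F\in\A_k(\Gamma)$, one has
\begin{equation}
\langle E_\eta,u\rangle=\int_X\psi_\eta\,(g\varphi)\,\bar u\,\dd\sigma,\qquad
\langle B_\eta,F\rangle=\int_Db_\eta\,(g\varphi)\,\bar F\,\dd v .
\label{cutoff}
\end{equation}
\end{proposition}
\begin{proof}
Replacing $\Gamma$ by $g^{-1}\Gamma g$, we may assume $g=1$. For a compact set $U\subset Y$,
\[ \int_U|H_t-\Theta\psi|\leq\sum_\gamma\int_{\gamma U}|\psi|\,|e^{-tL}\varphi-1| . \]
Each term tends to zero as $t\to\infty$, since $e^{-tL}\varphi\to1$ in $L^2(\mu)$. It is bounded by $(1+\sup|\varphi|)\int_{\gamma U}|\psi|$, which is summable by Proposition \ref{conv}. So $H_t\to\Theta\psi$ in $L^1_{loc}$.

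In particular $\langle H_t,H_0\rangle$ has a finite limit, because $H_0$ is bounded and has compact support modulo $\Gamma$. By (\ref{double}), $\|H_t-H_{t'}\|\to0$ as $t,t'\to\infty$. Thus $\Theta\psi$ is square-integrable and is the limit of $H_t$ in $L^2$. Eq.~(\ref{pair}) with $\nu=0$ then gives (\ref{cutoff}).
\end{proof}

Case (I) shows that an eigenfunction of positive eigenvalue has no component of frequency zero.

\begin{proposition}\label{zero}
If $u$ is an eigenfunction of eigenvalue $\lambda>0$, then for every $g\in G$ the mean value of $gu$ with respect to $\theta$ vanishes.
\end{proposition}
\begin{proof}
Since $gu$ is an eigenfunction for $g\Gamma g^{-1}$, we may assume $g=1$. Apply Proposition \ref{heat} in case (I) to an arbitrary $\varphi'\in C_c^\infty(\HH^d)$. Then
\[ \|H_t\|^2=\langle H_{2t},H_0\rangle\leq\|e^{-2tL}\varphi'\|_{L^1(\mu)}\sup|H_0| \]
remains bounded, whereas $\langle H_t,u\rangle=e^{\lambda t}\langle H_0,u\rangle$. Therefore $\int_X\varphi'\,\bar u\,\dd\sigma=\langle H_0,u\rangle=0$.
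\end{proof}

\section{The chiral Fourier-Helgason transformation on $\Gamma\backslash X$}

\subsection{Definition of the transforms and Plancherel formula}

\begin{definition}
For $k>d$, the chiral transform of weight $k$ of a function $f\in L^2(\Gamma\backslash X)$ is the section of ${\mathcal L}^k$ given on $C_1$ by $\tilde f_k(\xi)=\langle f,E_\xi\rangle$.
\end{definition}
When $f$ is also bounded, this is the absolutely convergent integral
\[ \tilde f_k(\xi)=\int_X[x\cdot\xi]^{-k}f(x)\,\dd\sigma(x),\qquad \xi\in C_\rightarrow\cup C_\leftarrow , \]
that is, the transform of section 6 of \cite{BM} applied to a periodic function.

\begin{theorem}\label{T1}
Let $\Gamma\subset O(2,d)$ act properly discontinuously on $X$.

a) Every positive eigenvalue of $\square$ in $L^2(\Gamma\backslash X)$ equals $\lambda_k$ for an admissible $k$.

b) Let $k>d$, and let $P_k$ be the orthogonal projection onto the eigenspace of $\lambda_k$. The map $f\mapsto\tilde f_k$ sends $L^2(\Gamma\backslash X)$ onto $\A_k(\Gamma)$, and
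\begin{equation}
\int_{\Gamma\backslash X}|P_kf|^2\,\dd\sigma=\frac1{\alpha_k\beta_k}\int_{\Gamma\backslash D}|\tilde f_k|^2\,\dd v .
\label{planch}
\end{equation}
In particular the multiplicity of $\lambda_k$ is $\dim\A_k(\Gamma)$.
\end{theorem}

By polarization, (\ref{planch}) is equivalent to the inversion formula
\[ P_kf=\frac1{\alpha_k\beta_k}\int_{\Gamma\backslash D}\tilde f_k(\xi)\,E_\xi\ \dd v(\xi), \]
understood in the weak sense. We derive the theorem from two propositions, which are proved in subsections 4.2 and 4.3.

\begin{proposition}\label{kernel}
For $k>d$, $\xi,\eta\in C_1$ and $F\in\A_k(\Gamma)$, one has
\[ \langle F,B_\eta\rangle=\beta_kF(\eta),\qquad\langle E_\eta,E_\xi\rangle=\alpha_kB_\eta(\xi). \]
\end{proposition}

\begin{proposition}\label{complete}
Let $u\neq0$ be an eigenfunction of eigenvalue $\lambda>0$. Then $\lambda=\lambda_k$ with $k$ admissible, and $\tilde u_k\neq0$.
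\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
Proposition \ref{complete} gives a). It also shows that the $E_\eta$ span a dense subspace of the eigenspace of $\lambda_k$. By Proposition \ref{kernel} the $B_\eta$ span a dense subspace of $\A_k(\Gamma)$, and
\[ \langle\alpha_kB_\eta,\alpha_kB_\xi\rangle=\alpha_k^2\beta_kB_\eta(\xi)=\alpha_k\beta_k\langle E_\eta,E_\xi\rangle . \]
So $E_\eta\mapsto\alpha_kB_\eta$ extends to a linear bijection $T$ of the eigenspace onto $\A_k(\Gamma)$ which multiplies scalar products by $\alpha_k\beta_k$. Finally
\[ (TP_kf)(\xi)=\beta_k^{-1}\langle TP_kf,B_\xi\rangle=\langle P_kf,E_\xi\rangle=\tilde f_k(\xi), \]
which proves b).
\end{proof}

\subsection{Composition of plane waves: the Bergman kernel of $\Gamma\backslash D$}

\begin{proof}[Proof of Proposition \ref{kernel}]
By conjugation we may take $\eta=\xi_0$. Write $F=a^{-k}h(z)$ on $C_\rightarrow$. By (\ref{cutoff}), $\langle F,B_{\xi_0}\rangle=\int_{\mathcal B}h\,\varphi\,\dd\mu$. The measure $\varphi\,\dd\mu$ is invariant under $z\mapsto e^{i\alpha}z$ and has total mass $\beta_k$. So the integral equals $\beta_kh(0)=\beta_kF(\xi_0)$.

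For the second formula, take the multiplier $\varphi$ of case (II) and put
\[ J(\xi)=\int_X\psi_{\xi_0}(x)\,\varphi(x)\,[x\cdot\xi]^{-k}\,\dd\sigma(x). \]
This function is holomorphic on $C^{(c)}$ and homogeneous of degree $-k$. The rotation $R_\alpha:\theta\mapsto\theta+\alpha$ acts on $\xi$ by $(a,a',\zeta)\mapsto(e^{-i\alpha}a,e^{i\alpha}a',\zeta)$, and a change of variables gives $J(R_\alpha\xi)=e^{ik\alpha}J(\xi)$.

On $C_\rightarrow$ write $J=a^{-k}j(\zeta/2a)$ with $j$ holomorphic in ${\mathcal B}$. Then $j(e^{i\alpha}z)=j(z)$, so $j$ is constant, equal to $J(\xi_0)=\alpha_k$. On $C_\leftarrow$ write $J=a'^{-k}j'(\zeta/2a')$. Then $j'(e^{i\alpha}z)=e^{-2ik\alpha}j'(z)$, and the Taylor series of $j'$ at the origin vanishes. Thus $J=\alpha_kb_{\xi_0}$.

Now apply (\ref{cutoff}) to $u=E_\xi$. Since $\overline{E_\xi(x)}=\sum_\gamma[x\cdot\gamma\xi]^{-k}$ converges in $L^1_{loc}(X)$, we obtain $\langle E_{\xi_0},E_\xi\rangle=\sum_\gamma J(\gamma\xi)=\alpha_kB_{\xi_0}(\xi)$.
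\end{proof}

\subsection{Completeness of the periodized plane waves}

\begin{proof}[Proof of Proposition \ref{complete}]
Let ${\mathcal V}$ be the weakly closed span of the translates $gu$, $g\in G$, in the space of distributions on $X$. It is stable under $G$, under the complexified Lie algebra of $G$, and under the projections onto the Fourier modes $e^{il\theta}$. Its elements satisfy $\square v=\lambda v$, and they are even if $-1\in\Gamma$. By Proposition \ref{zero}, their mode $l=0$ vanishes.

Since $G$ contains the reflection $\theta\mapsto-\theta$, there is a smallest $l\geq1$ such that ${\mathcal V}$ contains an element $v\neq0$ of mode $l$. Put $w=[x\cdot\bar\xi_0]=e^{-i\theta}\cosh r$, and write $v=w^{-l}h(y)$ with $h$ a distribution on $\R^d$. If $e_1,\dots,e_d$ is the standard basis of $\R^d$, the vector fields
\[ V_j(x)=[x\cdot\bar\xi_0]\,e_j-[x\cdot e_j]\,\bar\xi_0 \]
belong to the complexified Lie algebra. They satisfy $V_jw=0$ and $V_jy_i=w\,\delta_{ij}$. Hence $V_jv=w^{1-l}\partial_jh$ is an element of ${\mathcal V}$ of mode $l-1$, and must vanish. So $h$ is constant and $w^{-l}\in{\mathcal V}$.

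It follows that $\lambda=l(l-d)$. Then $l>d$ because $\lambda>0$, and $l$ is even if $-1\in\Gamma$. Put $k=l$, so that $\psi_{\xi_0}\in{\mathcal V}$. If $\tilde u_k$ were zero, (\ref{cutoff}) would show that all the translates of $u$, and therefore all the elements of ${\mathcal V}$, vanish on the test function $\bar\psi_{\xi_0}\varphi$. But $\psi_{\xi_0}$ takes the value $\alpha_k\neq0$ on it.
\end{proof}

\begin{remark}
If $\Gamma$ preserves the time orientation, it preserves $C_\rightarrow$ and $C_\leftarrow$. Each positive eigenspace is then the orthogonal sum of two complex conjugate subspaces, whose transforms are supported in $C_\rightarrow$ and in $C_\leftarrow$ respectively. The chiral decomposition of \cite{BM} thus passes to the quotient.
\end{remark}

\section{The multiplicities of the positive eigenvalues}

For $d=2$ we identify $\R^4$ with the space of real $2\times2$ matrices, so that $[x\cdot x]=\det x$ and $X=SL_2(\R)$. Left and right multiplications define two copies of $SL_2(\R)$ in $G$, which we call the factors. We say that $\Gamma$ is {\it exceptional} if $d=2$ and a subgroup of finite index of $\Gamma$ is a lattice in one of the factors.

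For a discrete subgroup $\Lambda$ of $SL_2(\R)$, let $S_k(\Lambda)$ be the space of holomorphic automorphic forms of weight $k$ on the upper half-plane $\HH^2$ with finite Petersson norm.

\begin{theorem}\label{T2}
Let $\Gamma\subset O(2,d)$ act properly discontinuously on $X$, and let $k$ be admissible.

a) If $\Gamma$ is not exceptional, in particular if $d\geq3$, then $\lambda_k$ is an eigenvalue of infinite multiplicity on $\Gamma\backslash X$.

b) Let $\Gamma$ be exceptional, and let $\Lambda$ be its intersection with the factor in question. The multiplicity of $\lambda_k$ is infinite if $S_k(\Lambda)\neq0$, and zero otherwise. It is infinite when $(k-2)\,{\rm area}(\Lambda\backslash\HH^2)>4\pi$, and in particular for $k\geq87$.
\end{theorem}

In view of Theorem \ref{T1}, the task is to compute $\dim\A_k(\Gamma)$.

\subsection{Transplantation of automorphic forms}

We use the Andreotti-Vesentini-H\"ormander theorem (\cite{De}, Chapter VIII, sections 4--6) in the following form.

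\vskip 0.2cm\noindent
{\bf (H)} {\sl Let a group act properly discontinuously by holomorphic isometries on a complete K\"ahler manifold $(Y,\omega)$. Let ${\mathcal E}$ be an equivariant Hermitian holomorphic line bundle whose curvature, added to the Ricci form, is at least $\varepsilon\omega$, with $\varepsilon>0$. Then every invariant $\db$-closed ${\mathcal E}$-valued $(0,1)$-form $q$ which is square-integrable on the quotient equals $\db v$ for an invariant section $v$ with $\|v\|\leq c_\varepsilon\|q\|$. The constant $c_\varepsilon$ depends only on $\varepsilon$.}

\vskip 0.2cm\noindent
The theorem is usually stated on a manifold. Fixed points make no difference, since the Bochner-Kodaira identity, the integrations by parts and the cut-off functions used in its proof all apply to invariant forms on $Y$. For the bundle ${\mathcal L}^k$ on $D$, the hypothesis holds with $\varepsilon=k-d$.

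\begin{definition}
A discrete subgroup $\Lambda$ of $G$ is a {\rm limit of conjugates} of $\Gamma$ if, for every compact set $\Omega\subset G$, there is $g\in G$ with $g^{-1}\Gamma g\cap\Omega=\Lambda\cap\Omega$.
\end{definition}

\begin{proposition}\label{transplant}
Let $k>d$ and let $\Lambda$ be a limit of conjugates of $\Gamma$. If $\A_k(\Lambda)$ has infinite dimension, so has $\A_k(\Gamma)$.
\end{proposition}
\begin{proof}
Let ${\mathcal F}\subset\A_k(\Lambda)$ be a subspace of finite dimension, and let $0<\delta<1/(2c_{k-d})$. By completeness there is a smooth $\Lambda$-invariant function $\chi$ on $D$, with compact support modulo $\Lambda$, such that $|\dd\chi|\leq\delta$ and $\|\chi F\|\geq\frac12\|F\|$ for all $F\in{\mathcal F}$. Then $\|\db(\chi F)\|\leq2\delta\|\chi F\|$. Write $\chi=\Theta_\Lambda\chi_0$ with $\chi_0\in C_c^\infty(D)$, so that $\chi F=\Theta_\Lambda(\chi_0F)$.

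The set $\Omega$ of all $g\in G$ such that $g\,{\rm supp}\,\chi_0$ meets ${\rm supp}\,\chi_0$ is compact. For $f=\chi_0F$ or $f=\db(\chi_0F)$, the number
\[ \|\Theta_\Lambda f\|^2=\sum_{\gamma\in\Lambda}\int_D(\gamma f,f)\,\dd v \]
depends only on $\Lambda\cap\Omega$. Choose a conjugate $\Gamma'$ of $\Gamma$ with $\Gamma'\cap\Omega=\Lambda\cap\Omega$, and put $F'=\Theta_{\Gamma'}(\chi_0F)$. On $\Gamma'\backslash D$ we have $\|F'\|=\|\chi F\|$ and $\|\db F'\|\leq2\delta\|F'\|$.

If $F\neq0$, (H) shows that the distance from $F'$ to $\A_k(\Gamma')$ is less than $\|F'\|$. The linear map which sends $F$ to the orthogonal projection of $F'$ on $\A_k(\Gamma')$ is therefore injective. So $\dim\A_k(\Gamma)=\dim\A_k(\Gamma')\geq\dim{\mathcal F}$.
\end{proof}

\subsection{The case $d\geq3$}

Theorem 1.1 of \cite{FG} concerns a discrete subgroup of infinite covolume in a connected centre-free simple Lie group of real rank at least two. It states that the associated locally symmetric space has unbounded injectivity radius. Equivalently, given a compact set, some conjugate of the subgroup has no non-trivial element in that set.

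\begin{proposition}\label{high}
If $d\geq3$, then $\Gamma\cap\{\pm1\}$ is a limit of conjugates of $\Gamma$.
\end{proposition}
\begin{proof}
We work in $G'=G/\{\pm1\}$, acting on $X/\{\pm1\}$, and still write $\Gamma$ for the image of $\Gamma$. The identity component $G'_0$ is centre-free, simple and of real rank two. Fix $x_0\in X/\{\pm1\}$ and a bounded open neighbourhood $U$ of $x_0$. The set $\{g\in G'_0;\ gx_0\in U\}$ has infinite Haar measure, because the stabilizer of $x_0$ is not compact. By properness it meets each orbit $\Gamma g$ in a bounded number of points. So $\Gamma\cap G'_0$ has infinite covolume.

By \cite{FG} there are conjugates $\Gamma_n$ of $\Gamma$ such that the non-trivial elements of $\Gamma_n\cap G'_0$ leave every compact set as $n\to\infty$. It remains to deal with the other components of $G'$, which are finite in number. For large $n$, two elements of $\Gamma_n$ in the same component and in a given compact set coincide, since their ratio is a bounded element of $G'_0$. After passing to a subsequence, there is thus a finite set $\Sigma\subset G'\setminus G'_0$ containing all the accumulation points of all sequences $\gamma_n\in\Gamma_n\setminus\{1\}$.

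The elements of $\Sigma$ are not scalar, so there is a real null vector $e$ which is an eigenvector of none of them. Take a null vector $e'$ with $[e\cdot e']=1$. Let $\tau_t$ multiply $e$ by $t$ and $e'$ by $t^{-1}$, and fix their orthogonal complement. For $s\in\Sigma$, the vector $\tau_t^{-1}s\tau_te=t\,\tau_t^{-1}(se)$ tends to infinity with $t$. Given a compact set $\Omega$, we can therefore fix $t$ so that $\tau_t\Omega\tau_t^{-1}$ misses $\Sigma$. Then $\tau_t^{-1}\Gamma_n\tau_t\cap\Omega\subset\{1\}$ for large $n$.
\end{proof}

For admissible $k$, the space $\A_k(\Gamma\cap\{\pm1\})$ contains all the sections $b_{\xi_0}h(z)$ with $h$ a polynomial. Propositions \ref{transplant} and \ref{high} now prove Theorem \ref{T2} for $d\geq3$.

\subsection{The case $d=2$}

The elements of $G$ are the maps $x\mapsto g_1xg_2^{-1}$ (first kind) and $x\mapsto g_1x^Tg_2^{-1}$ (second kind), with $\det g_1=\det g_2=\pm1$. The pair $(g_1,g_2)$ is determined up to a common sign. Let $G_0$ be the identity component of $G$.

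We apply Theorem 1.1 of \cite{Kas} to the action of $SL_2(\R)\times SL_2(\R)$ on $SL_2(\R)$. It states that for a properly discontinuous subgroup, one of the two inequalities $\|g_2\|<\|g_1\|$, $\|g_1\|<\|g_2\|$ holds for all elements with finitely many exceptions. Conjugating $\Gamma$ by the transposition if necessary, we assume that the first one holds for $\Gamma\cap G_0$. As this subgroup has finite index, there is $c$ such that $\|g_2\|\leq c\|g_1\|$ on $\Gamma$. Hence
\begin{equation}
\text{for every $R$, only finitely many elements of $\Gamma$ satisfy }\|g_1\|\leq R .
\label{finite}
\end{equation}
Let $\Lambda\subset SL_2(\R)$ be the intersection of $\Gamma$ with the left factor. It contains $-1$ if and only if $\Gamma$ does.

\begin{proposition}\label{low}
$\Lambda$ is a limit of conjugates of $\Gamma$. It is a lattice in $SL_2(\R)$ if and only if $\Gamma$ is exceptional, and it then has finite index in $\Gamma$.
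\end{proposition}
\begin{proof}
Since $\Gamma$ is countable, there is $e\in\R^2\setminus\{0\}$ which is an eigenvector of none of the non-scalar matrices $g_2$ occurring in $\Gamma$. Complete it to a basis, and let $\tau_t$ be the matrix ${\rm diag}(t,t^{-1})$ in this basis. Conjugation by $x\mapsto x\tau_t^{-1}$ changes $(g_1,g_2)$ into
\[ (g_1,\ \tau_t^{-1}g_2\tau_t)\quad\text{(first kind)},\qquad(g_1(\tau_t^{-1})^T,\ \tau_t^{-1}g_2)\quad\text{(second kind)}. \]
It fixes the elements of $\Lambda$. Let $\Omega\subset G$ be compact.

By (\ref{finite}), only finitely many elements of the first kind can ever be carried into $\Omega$. Those not in $\Lambda$ have $g_2$ non-scalar, so they leave $\Omega$ for large $t$, by the choice of $e$.

If an element of the second kind is carried into $\Omega$, then $\|g_1\|$ and $\|g_2\|$ both lie within a factor $c_\Omega$ of $\|\tau_t\|$, where $c_\Omega$ depends only on $\Omega$. The Cartan decompositions of $g_1$ and $g_2$ then show that the element sends some point of $SO(2)\subset X$ into a compact set depending only on $c_\Omega$. By properness it belongs to a finite set independent of $t$, which is impossible for large $t$. This proves the first assertion.

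By (\ref{finite}), the homomorphism $(g_1,g_2)\mapsto\pm g_1$ from $\Gamma\cap G_0$ to $PSL_2(\R)$ has finite kernel and discrete image. So if $\Lambda$ is a lattice, it has finite index in $\Gamma$. Conversely, if $\Gamma$ is exceptional, (\ref{finite}) shows that the factor concerned is the left one.
\end{proof}

\begin{proposition}\label{product}
Let $k\geq3$. The space $\A_k(\Lambda)$ has infinite dimension if $S_k(\Lambda)\neq0$, and is zero otherwise.
\end{proposition}
\begin{proof}
The points of $C^{(c)}$ are the rank one matrices $\xi=c\,(z_1,1)^T(z_2,1)$ for which $[\xi\cdot\bar\xi]=-2|c|^2\,{\rm Im}z_1\,{\rm Im}z_2$ is positive. A section $F=c^{-k}h(z_1,z_2)$ is $\Lambda$-invariant if and only if $h$ is automorphic of weight $k$ in $z_1$. Its squared norm is a constant times the integral of $|h|^2|{\rm Im}z_1\,{\rm Im}z_2|^{k-2}$, with $z_1$ taken modulo $\Lambda$.

If $0\neq f\in S_k(\Lambda)$, the functions $f(z_1)(z_2-i)^{-n}$, $n\geq k$, on the component ${\rm Im}z_1>0>{\rm Im}z_2$ are independent elements of $\A_k(\Lambda)$. If $S_k(\Lambda)=0$, every $F\in\A_k(\Lambda)$ vanishes on that component by Fubini's theorem. The same applies to $\overline{F(\bar\xi)}$, so $F=0$.
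\end{proof}

For lattices the next statement is a classical consequence of the Riemann-Roch theorem. We give a proof which also covers infinite area.

\begin{proposition}\label{area}
Let $k\geq3$, with $k$ even if $-1\in\Lambda$. If $(k-2)\,{\rm area}(\Lambda\backslash\HH^2)>4\pi$, then $S_k(\Lambda)\neq0$.
\end{proposition}
\begin{proof}
On the Riemann surface $\Lambda\backslash\HH^2$ choose a point $p$ which is not a branch point, and a local coordinate $\zeta$ centred at $p$. By the hypothesis there are $\varepsilon>0$ and a smooth function $\phi$, compactly supported away from the branch points, with $0\leq\phi\leq k-2-\varepsilon$ and $\int\phi=4\pi$.

Let $\chi$ be a cut-off function equal to $1$ near $p$, and $\Delta$ the hyperbolic Laplacian. We solve
\[ \Delta\rho=4\pi\delta_p-\phi,\qquad\rho=\chi\log|\zeta|^2+\rho_1 . \]
This amounts to $\Delta\rho_1=\phi_1$, where $\phi_1$ is smooth, of compact support and of integral zero. By the Poincar\'e inequality on a domain containing ${\rm supp}\,\phi_1$, the functional $\int(|\dd\rho_1|^2+2\phi_1\rho_1)$ has a minimizer among the functions of finite energy, unique up to a constant. It is a smooth solution. Truncating it at its extreme values on ${\rm supp}\,\phi_1$ does not increase the functional, so it is bounded. Thus $\rho$ is bounded above.

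Let ${\mathcal E}$ be the $\Lambda$-equivariant line bundle on $\HH^2$ whose holomorphic sections are the forms of weight $k$ vanishing above $p$. The expression $|f|^2({\rm Im}z)^ke^{-\rho}$ defines a smooth metric on ${\mathcal E}$. Since $\Delta\log{\rm Im}z=-1$, its curvature added to the Ricci form is a positive constant times $(k-2-\phi)$ times the area form. So (H) applies.

By the parity condition, there is a smooth invariant form $f_0$ of weight $k$, supported near the points above $p$, which is holomorphic and non-zero in a smaller neighbourhood of them. Solve $\db v=\db f_0$ in ${\mathcal E}$. Then $f_0-v$ is holomorphic, and it is non-zero above $p$ because $v$ vanishes there. It has finite Petersson norm because $\rho$ is bounded above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2} for $d=2$]
If $S_k(\Lambda)\neq0$, Propositions \ref{transplant}, \ref{low} and \ref{product} give $\dim\A_k(\Gamma)=\infty$. If $\Gamma$ is not exceptional, $\Lambda\backslash\HH^2$ has infinite area, so by Proposition \ref{area} this applies to every admissible $k$.

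If $\Gamma$ is exceptional, $\Lambda$ has finite index, so $\A_k(\Gamma)\subset\A_k(\Lambda)$. This space is zero when $S_k(\Lambda)=0$. The last assertion follows from Proposition \ref{area} and Siegel's inequality ${\rm area}(\Lambda\backslash\HH^2)\geq\pi/21$ \cite{Si}.
\end{proof}

\begin{remark}
The condition $k>d$ cannot be dropped from Theorem \ref{T2}a). For $d=2$ the plane waves with $k=2$ are square-integrable on $X$, with eigenvalue $0$. Let $\Gamma\subset SL_2(\R)$ uniformize $\C\setminus{\mathbb Z}$. The kernel of $\square$ in $L^2(\Gamma\backslash SL_2(\R))$ is made of copies of the trivial representation and of the discrete series of weight two. Neither occurs, since $\C\setminus{\mathbb Z}$ has infinite area and carries no non-zero square-integrable holomorphic one-form.
\end{remark}

\section{Conclusion: the stable spectrum of closed anti-de Sitter manifolds}

A closed anti-de Sitter 3-manifold $M$ is complete \cite{Kl}, and it is a quotient of a finite covering of $X/\{\pm1\}$ (\cite{KR}, Theorem 7.2). Its holonomy group, lifted to a subgroup $\Gamma_M\ni-1$ of $O(2,2)$, therefore acts properly discontinuously on $X$. The map $M\to\Gamma_M\backslash X$ is a finite covering of orbifolds, so it embeds the eigenspaces of $\Gamma_M\backslash X$ in those of $M$.

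\begin{theorem}\label{T3}
Let $M$ be a closed anti-de Sitter 3-manifold.

a) For every integer $m\geq44$, the eigenvalue $4m(m-1)$ of $M$ has infinite multiplicity and infinite stable multiplicity.

b) The multiplicity is infinite for every $m\geq2$ if $\Gamma_M$ is not exceptional, and also if $M$ is the quotient of $PSL_2(\R)$ by a torsion-free subgroup of $PSL_2(\R)\times PSL_2(\R)$.

c) There is such a manifold on which $4m(m-1)$ is not an eigenvalue for $m=43$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{T2} with $k=2m$. The bound $k\geq87$ does not depend on the structure, so it holds for all its deformations. This gives a).

In b) only the torsion-free exceptional case needs an argument. There $\Lambda\backslash\HH^2$ is a closed surface, of area at least $4\pi$, and the area condition holds for $k\geq4$.

For c), let $\Lambda$ be the inverse image in $SL_2(\R)$ of the $(2,3,7)$ triangle group, and $M=\Lambda\backslash SL_2(\R)$. The classical dimension formula (\cite{Sh}, section 2.6) gives
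\[ \dim S_{86}(\Lambda)=-85+\lfloor43\cdot\tfrac12\rfloor+\lfloor43\cdot\tfrac23\rfloor+\lfloor43\cdot\tfrac67\rfloor=-85+21+28+36=0 , \]
and Theorem \ref{T2}b) applies.
\end{proof}

Part a) answers the question of \cite{Kan1}. It also shows that, for closed anti-de Sitter 3-manifolds, the asymptotic behaviour of the stable multiplicities of these eigenvalues carries no geometric information (compare Question 6.14 of \cite{KanK}).

\vskip 0.2cm
In dimension at least four the outcome is simpler still. Whether or not $\Gamma\backslash X$ is compact, standard or sharp, its positive eigenvalues are exactly those of $X$, or of $X/\{\pm1\}$ when $-1\in\Gamma$, and all have infinite multiplicity. The inequality $k>d$ has played three roles in this result: it makes the eigenvalue positive, it makes the plane waves integrable on $X$, and it is the curvature condition for solving the Cauchy-Riemann equations on the chiral domains.

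\begin{thebibliography}{99}

\bibitem{Be} Yu. M. Berezanskii, {\it Expansions in eigenfunctions of selfadjoint operators}, Amer. Math. Soc. (1968).

\bibitem{BM} J. Bros and U. Moschella, Fourier analysis and holomorphic decomposition on the one-sheeted hyperboloid, arXiv preprint (November 2003).

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, J. Differential Geom. {\bf 17} (1982).

\bibitem{Ch} P. R. Chernoff, Essential self-adjointness of powers of generators of hyperbolic equations, J. Funct. Anal. {\bf 12} (1973).

\bibitem{DW} D. DeGeorge and N. Wallach, Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$, Ann. of Math. {\bf 107} (1978).

\bibitem{De} J.-P. Demailly, {\it Complex analytic and differential geometry}, Institut Fourier (2012).

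\bibitem{FG} M. Fraczyk and T. Gelander, Infinite volume and infinite injectivity radius, Ann. of Math. {\bf 197} (2023); arXiv:2101.00640.

\bibitem{GKO} S. Gindikin, B. Kr\"otz and G. \'Olafsson, Horospherical model for holomorphic discrete series and horospherical Cauchy transform, Compositio Math. {\bf 142} (2006).

\bibitem{Gr} A. Grigor'yan, {\it Heat kernel and analysis on manifolds}, Amer. Math. Soc. (2009).

\bibitem{ILMM} L. Ioos, W. Lu, X. Ma and G. Marinescu, Bergman kernels and Poincar\'e series, arXiv:2603.04842.

\bibitem{Kan1} K. Kannaka, Linear independence of generalized Poincar\'e series for anti-de Sitter 3-manifolds, SIGMA {\bf 17} (2021), 042; arXiv:2005.03308.

\bibitem{Kan2} K. Kannaka, Counting orbits of certain infinitely generated non-sharp discontinuous groups for the anti-de Sitter space, arXiv:1907.09303.

\bibitem{KanK} K. Kannaka and T. Kobayashi, Zariski-dense deformations of standard discontinuous groups for pseudo-Riemannian homogeneous spaces, arXiv:2507.03476.

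\bibitem{Kas} F. Kassel, Proper actions on corank-one reductive homogeneous spaces, J. Lie Theory {\bf 18} (2008); arXiv:0807.3980.

\bibitem{KK1} F. Kassel and T. Kobayashi, Poincar\'e series for non-Riemannian locally symmetric spaces, Adv. Math. {\bf 287} (2016), 123--236.

\bibitem{KK2} F. Kassel and T. Kobayashi, {\it Spectral analysis on standard locally homogeneous spaces}, arXiv:1912.12601.

\bibitem{KT} F. Kassel and N. Tholozan, Sharpness of proper and cocompact actions on reductive homogeneous spaces, arXiv:2410.08179.

\bibitem{Kl} B. Klingler, Compl\'etude des vari\'et\'es lorentziennes \`a courbure constante, Math. Ann. {\bf 306} (1996), 353--370.

\bibitem{KR} R. S. Kulkarni and F. Raymond, 3-dimensional Lorentz space-forms and Seifert fiber spaces, J. Differential Geom. {\bf 21} (1985).

\bibitem{LZ} Z. Lu and S. Zelditch, Szeg\H{o} kernels and Poincar\'e series, arXiv:1309.7088.

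\bibitem{MO} S. Mehdi and M. Olbrich, Harmonic analysis on compact standard quotients of non-Riemannian semisimple symmetric spaces, arXiv:2607.25528.

\bibitem{Sh} G. Shimura, {\it Introduction to the arithmetic theory of automorphic functions}, Princeton Univ. Press (1971).

\bibitem{Si} C. L. Siegel, Some remarks on discontinuous groups, Ann. of Math. {\bf 46} (1945).

\bibitem{Sun} J. Sun, On the Bergman kernel of complex hyperbolic manifolds, arXiv:2511.16240.

\end{thebibliography}

\end{document}
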